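\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\IF}{\mathbb F}
\newcommand{\XX}{\mathcal X}
\newcommand{\RR}{\mathcal R}
\newcommand{\NN}{\mathcal N}
\newcommand{\VV}{\mathcal V}
\newcommand{\TT}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\sN}{\mathsf N}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}

\title{On ancient Ricci flows asymptotic to the round cylinder}
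\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the ancient Ricci flows whose tangent flow at infinity is the round cylinder $S^{n-1}\times\R$, in every dimension $n\ge4$ and with no sign condition on the curvature. They are the cylinder, the Bryant soliton and Perelman's solution. The classification includes singular limit flows, and it gives canonical neighborhoods near every neck singularity of a closed Ricci flow. The proof combines the rigidity of the cylinder, an averaging argument for a solution of the heat equation, and the positive mass theorem.
\end{abstract}

\tableofcontents

\section{Introduction}

A Ricci shrinker is a complete Riemannian manifold $(M^n,g)$ carrying a function $f$ with
\[
\Rc+\na^2f=\tfrac12g .
\]
By Bamler's theory \cite{Ba1,Ba2,Ba3}, blowing up a closed Ricci flow at a fixed singular point, or blowing down a noncollapsed ancient flow, produces a possibly singular shrinker, called a tangent flow. The model for a pinching neck is the round cylinder $S^{n-1}\times\R$.

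Li--Wang \cite{LW} and Colding--Minicozzi \cite{CM} proved that this cylinder is isolated among shrinkers. Li--Zhang \cite{LZ} treated more general Einstein cross-sections, and deduced that a cylindrical tangent flow is unique, both at a singular point and at infinity. Their hypotheses on the cross-section have since been weakened \cite{FL26}, and convergence in a fixed gauge is now known \cite{FL25,Li}.

These results describe a flow at its self-similar scale. To perform surgery one also has to understand blow-ups along arbitrary sequences of points. This leads to the question of which ancient flows emanate from the cylinder. In dimension three the answer is due to Brendle \cite{Br20} and Brendle--Daskalopoulos--\v Se\v sum \cite{BDS}. In higher dimensions it is known under positivity assumptions on the curvature \cite{BN,BDNS}. For mean curvature flow, Choi--Haslhofer--Hershkovits--White \cite{CHHW} answered the corresponding question without any convexity assumption. They control the cap at the end of the neck by moving planes, a method with no known counterpart for Ricci flow.

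Our main result removes the positivity assumptions for Ricci flow.

\begin{thm}[Main Theorem]\label{thm:A}
Let $(M^n,g(t))_{t\le0}$, $n\ge4$, be a complete ancient Ricci flow with bounded curvature on compact time intervals and $\inf_{t,\tau}\boldsymbol\mu(g(t),\tau)>-\infty$. Suppose that a tangent flow at infinity is the round cylinder $S^{n-1}\times\R$. Then, up to scaling and time translation, the flow is the shrinking cylinder, the Bryant soliton, or Perelman's ancient solution on $S^n$.
\end{thm}

We prove the same statement for the possibly singular limit flows of Bamler's theory (Theorem \ref{thm:main}). It has the following application, in which $\nu_{x,t;s}$ is the conjugate heat kernel measure and $H_n=(n-1)\pi^2/2+4$.

\begin{thm}[Canonical neighborhoods]\label{thm:B}
Let $(M^n,g(t))_{t\in[-T,0)}$, $n\ge4$, be a Ricci flow on a closed connected manifold. Let $(\mu_t)$ be a conjugate heat flow with $\operatorname{Var}(\mu_t)\le H_n|t|$, one of whose tangent flows is $S^{n-1}\times\R$. For every $\ep>0$ there is $\delta>0$ such that, if
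\[
t\in(-\delta^2,0)\quad\text{and}\quad d_{W_1}^{g(-\delta^2)}(\nu_{x,t;-\delta^2},\mu_{-\delta^2})<\delta,
\]
then $R(x,t)>0$, and the flow pointed at $(x,t)$ and rescaled by $R(x,t)$ is $\ep$-close to a pointed shrinking cylinder or Bryant soliton.
\end{thm}

Brendle \cite{Br14} proved that an asymptotically cylindrical steady soliton with positive sectional curvature is the Bryant soliton. Four-dimensional steady solitons with cylindrical tangent flows were studied in \cite{BCDMZ}. Theorem \ref{thm:A} gives:

\begin{cor}
A complete steady Ricci soliton with bounded curvature and bounded entropy whose tangent flow at infinity is $S^{n-1}\times\R$, $n\ge4$, is the Bryant soliton.
\end{cor}

The simple connectedness of the cross-section matters, since Appleton \cite{Ap} constructed smooth steady solitons asymptotic to $S^3/\mathbb Z_k\times\R$ for $k\ge3$. We do not treat the cylinders $S^{n-k}\times\R^k$ with $k\ge2$.

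The proof has three main ingredients.

(I) The dominant mode on a neck.

By the rigidity of the cylinder, a neck remains a neck backward in time. To leading order, the slope of its radius is an affine function of the axial coordinate. This reduces the problem to flows with monotone necks, which converge exponentially to the Bryant soliton at spatial infinity. The dichotomy between a constant and a linear slope is familiar from \cite{Br20,CHHW}, and the decay of the non-symmetric modes is a form of Brendle's neck improvement \cite{Br20,BN}. This part may overlap with what the PDE--ODI principle of Bamler--Lai yields; see the discussion in \cite{FL26}.

(II) The cap is steady on average.

At this stage nothing is known about the cap, which may be singular. For a solution of the heat equation $\square u=0$,
\[
\square\bigl(R-2\Delta u+1-|\na u|^2\bigr)=2|\Rc-\na^2u|^2 .
\]
For a suitable $u$, the function in parentheses is nonnegative. We use the Bianchi identity on the neck to show that its time average vanishes there, and then a volume identity to show that it vanishes on the cap.

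(III) The positive mass theorem.

We compare $|\na u|$ with its value on the Bryant soliton, and apply the conformal factor that makes the Bryant soliton flat. In the limit, the new metric has nonnegative scalar curvature and zero mass. This scheme is borrowed from the uniqueness theory of static stars \cite{BS,LM}. On an exact steady soliton, the identity behind the comparison is a version of those in \cite{Br11,CCCMM}.

The paper is arranged as follows. Section 2 collects the results that we quote and some first consequences. Sections 3 and 4 carry out (I), and Section 5 carries out (II) and (III). In Section 6 we show that the curvature operator is positive, so that \cite{BN,BDNS} apply. Section 7 contains the proof of Theorem \ref{thm:B}.

\section{Limit flows and necks}

Throughout, $n\ge4$ and $m=n-1$. The operator $\square=\partial_t-\Delta$ acts on tensors by Uhlenbeck's trick.

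\begin{defn}
Fix $Y>0$. A \textbf{limit flow} $\XX$ is an $\IF$-limit over $(-\infty,0)$ of complete connected Ricci flows $(M_i^n,g_i(t))_{t\in[-T_i,0]}$, pointed at time $0$. Here each flow has bounded curvature, $T_i\to\infty$, and $\boldsymbol\mu(g_i(t),\tau)\ge-Y$ for $\tau\le T_i$. We call these flows \textbf{approximants}. We call $\XX$ \textbf{asymptotically cylindrical} if a tangent flow at infinity is $S^m\times\R$.
\end{defn}

We use the following facts from \cite{Ba1,Ba2,Ba3}; see \cite{Ba4} for noncompact approximants.

\begin{itemize}
\item[(F1)] Any sequence of pointed, parabolically rescaled limit flows subconverges to a limit flow. The pointed Nash entropy $\NN_x(\tau)$ passes to the limit, and the convergence is smooth on the regular part $\RR$ of the limit. Each slice $\RR_t$ is connected, and $\XX_t$ is its metric completion.
\item[(F2)] $\NN_x(\tau)$ is nonincreasing in $\tau$, and it is constant only on metric solitons. The tangent flows at infinity and $\NN_x(\infty)$ do not depend on $x$. A point with a Euclidean tangent flow is regular. A tangent flow with Ricci-flat regular part is a static cone whose singular set has codimension at least four.
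\item[(F3)] Pseudolocality \cite{Pe,Lu} applies to the approximants. The resulting bounds on a connected parabolic region pass to $\XX$, where the region is unscathed as long as one of its worldlines survives \cite[Theorem 9.24]{Ba2}.
\end{itemize}

By (F3) and uniqueness \cite{CZ}, if $\XX_{t_0}$ is smooth with bounded curvature, then $\XX$ agrees with the bounded-curvature flow starting there for as long as the latter exists. If it exists through time $0$, any convergence to $\XX$ as in (F1) is smooth through time $0$. We also refer to these consequences as (F3).

We quote three further theorems. Let $\mathbf d(x,\tau)$ be the $\IF$-distance over $[-2,-1/2]$ between the cylindrical soliton and the flow pointed at $x$ and rescaled by $\tau^{-1}$.

\begin{thm}[{\cite[Proposition 6.3 and the proofs of Theorems 6.4, 6.6]{LZ}}]\label{thm:rig}
There is $\eta_0>0$ such that a limit flow which is a metric soliton at $\IF$-distance at most $\eta_0$ from the cylinder is the cylinder.
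\end{thm}

\begin{thm}[\cite{BN,BDNS}]\label{thm:kappa}
Consider a complete $\kappa$-noncollapsed ancient flow with bounded, positive curvature operator and uniformly positive isotropic curvature. If it is noncompact, it is the Bryant soliton. If the manifold is $S^n$, it is the round sphere or Perelman's solution.
\end{thm}

\begin{thm}[\cite{SY79} for $n\le7$, \cite{SY22} in general]\label{thm:pmt}
If $X^n$ is closed, then $T^n\#X$ has no metric of positive scalar curvature.
\end{thm}

For nonorientable $X$ this follows by passing to the orientation cover.

The entropy $\Theta$ of the cylinder satisfies $\Theta\ge\log(2/e)>-\log2$. By (F2), asymptotically cylindrical flows and all their limits satisfy $\NN\ge\Theta$.

\begin{lem}\label{lem:rem}
If $\NN\ge\Theta$ and $|\Rm|$ is bounded on $\RR_{\le t_0}$, then $\XX_{\le t_0}$ is smooth.
\end{lem}
\begin{proof}
A tangent flow at a singular point is a static cone with flat regular part. Taking iterated tangent flows, we reach a singular cone $\R^j\times C(\Sigma)$ with $\Sigma$ smooth. Then $\Sigma=S^{n-j-1}/\Gamma$ with $\Gamma\ne1$, and the entropy is $-\log|\Gamma|<\Theta$.
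\end{proof}

A point $x\in\RR$ is an \textbf{$\ep$-neck} if, after rescaling and time translation, a neighborhood of $x$ is $\ep$-close in $C^{[1/\ep]}$ to the region $|z|\le\ep^{-1}$, $-\ep^{-1}\le t\le-1$ of the cylinder $2(m-1)|t|g_{S^m}+dz^2$, with $x$ at $z=0$, $t=-1$. Let $\VV_\ep$ be the set of $\ep$-necks. Points of its boundary $\partial\VV_\ep$ in $\RR$ are $2\ep$-necks but not $\ep/2$-necks. We write $x(s)$ for the worldline of $x$.

On a neck, $\Rc$ has a simple lowest eigenvalue $K$, with unit eigenvector $\pm\xi$. We set
\[
\ell=\frac{m}{2(R-2K)},\qquad \lambda=\na_\xi\ell,\qquad \vartheta=\frac{\lambda^2}{\ell}.
\]
On the cylinder, $\ell=|t|$.

\begin{lem}\label{lem:back}
For every $\ep>0$ there is $\delta>0$ with the following property. If $\NN\ge\Theta$ and $x\in\VV_\delta$, then $\XX$ is asymptotically cylindrical, and $x(s)$ exists and is an $\ep$-neck at all earlier times. As $s\to-\infty$, $x(s)$ is an $o(1)$-neck with $\ell(x(s))\sim|s|$, and the axial distance between two such worldlines is $o(\sqrt{|s|})$.
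\end{lem}
\begin{proof}
Let $\ell(x)=1$ and $\eta\le\eta_0$. Choose $\Lambda$ so that on the exact cylinder $\mathbf d(x,\tau)<\eta/2$ for $\tau\ge\Lambda$. We claim that $\mathbf d(x,\tau)<\eta$ for all $\tau\ge\Lambda$ if $\delta$ is small. Otherwise take counterexamples with $\delta_j\to0$, and let $\tau_j$ be the first scale at which $\mathbf d=\eta$. Then $\tau_j\to\infty$. By monotonicity and $\NN\ge\Theta$, the limit at the scales $\tau_j$ has constant entropy. This contradicts Theorem \ref{thm:rig}. The same theorem now gives $\mathbf d(x,\tau)\to0$ as $\tau\to\infty$.

By smooth convergence, for each $\tau\ge\Lambda$ the flow is almost cylindrical near the center of $\nu_x$ at backward times in $[\tau,4\tau]$, and this center is almost static. Let $z(\tau)$ be the axial distance from the worldline to the center. While $z(\tau)\le\sqrt\tau$, we have $z(4\tau)\le z(\tau)+\eta'\sqrt\tau$, where $\eta'$ is small with $\eta$ and tends to $0$ as $\tau\to\infty$. By induction $z(\tau)/\sqrt\tau$ stays small and tends to $0$. Finally, two conjugate heat kernels stay at bounded $W_1$-distance backward in time.
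\end{proof}

Fix a small $\ep_0=\ep_0(n)$. We will use the following maximum principle repeatedly.

\begin{lem}\label{lem:mp}
Let $\VV\subset\RR_{\le t_0}$ be a closed set of $\ep_0$-necks. Let $\phi$ be continuous and bounded above on $\VV$, with $\phi\le0$ on the relative boundary of $\VV$. Suppose that, wherever $\phi>0$, it is smooth and
\[
\ell\,\square\phi\le C\sqrt\ell\,|\na\phi|-a(\phi),
\]
where $a$ is continuous and positive on $(0,\infty)$. Then $\phi\le0$.
\end{lem}
\begin{proof}
Suppose $\sup\phi>0$, and pick $x$ with $\phi(x)>\sup\phi-\eta$. In the neck coordinates at $x$, maximize $\phi-2\eta(z^2-1-t)$ over $\VV\cap\{|z|\le1,\ -2\le t\le-1\}$. For small $\eta$ the maximum is not on the parabolic boundary. At the maximum, $\sqrt\ell|\na\phi|\le C\eta$ and $\ell\,\square\phi\ge-C\eta$. Letting $\eta\to0$ gives $a(\sup\phi)\le0$.
\end{proof}

\section{The dominant mode on a neck}

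Where the curvature tensor is close to that of a cylinder, let $\Pi=g-\xi\otimes\xi$, and let $\top$ denote projection to $\xi^\perp$. Put $k=1/(2(m-1)\ell)$. Writing $\wedge$ for the Kulkarni--Nomizu product, we decompose
\[
\Rm=\mathsf A\wedge g+\sN,\qquad \mathsf A=\tfrac k2g-(k-\tfrac Km)\,\xi\otimes\xi .
\]
The first term is the $O(m)$-invariant part of $\Rm$, with sectional curvatures $k$ and $K/m$. For a small constant $c_0(n)>0$, set
\[
Z=(\ell\,\sN,\ c_0\ell^{3/2}\na^\top R),\qquad U=(\ell\,\sN,\ \ell K,\ \ell^{3/2}\na\Rm).
\]
Thus $Z$ measures the failure of rotational symmetry, and $U$ the deviation from a cylinder. We write $O([Z]_j)$ for an expression linear in $Z,\dots,\na^jZ$ whose coefficients are bounded, with all derivatives, at the scale $\sqrt\ell$.

\begin{lem}\label{lem:alg}
Let $\gamma=\frac1{2m}$ and $H=\frac{\lambda}{2\ell}\cdot\frac{k}{k-K/m}$. The following hold on an $\ep_0$-neck.
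\begin{enumerate}
\item[(a)] $\na^\top\ell$, $\na^\top K$, $\na\xi-H\Pi$ and $(\square\xi)^\top$ are $O([Z]_1)$, and
\begin{equation}\label{E:ric}
K=-m(\na_\xi H+H^2)+O([Z]_2).
\end{equation}
\item[(b)] $\square Z=O([Z]_1)$, and
\begin{equation}\label{E:Z}
\ell\,\square|Z|^2\le-\tfrac{19}{10}\,\ell|\na Z|^2-2\gamma|Z|^2 .
\end{equation}
\item[(c)] $\square U=O([U]_0)$, while $\square\ell+1$ and $\square\lambda$ are at least quadratic in $(U,\na U)$.
\end{enumerate}
\end{lem}
\begin{proof}
Scale so that $\ell=1$ at the given point. Indices $a,b,c,d$ refer to $\xi^\perp$.

(a) Multiplication by $g$ is injective on $\Lambda^2\otimes\Lambda^1$ when $n\ge4$. Hence the second Bianchi identity gives $\na_i\mathsf A_{jl}-\na_j\mathsf A_{il}=O(\na\sN)$. The components $(a,b,c)$, $(a,\xi,c)$ and $(a,\xi,\xi)$ show that
\[
\na_ak,\qquad \tfrac12(\na_\xi k)\delta_{ac}+(k-\tfrac Km)\na_a\xi_c,\qquad \tfrac1m\na_aK+(k-\tfrac Km)\na_\xi\xi_a
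\]
are $O(\na\sN)$. Since $R=m(m-1)k+2K$, we also get $\na^\top K=\frac12\na^\top R+O(\na\sN)$. This proves the first three claims. The fourth follows by applying $\square$ to $\Rc(\xi)=K\xi$. The identity $K=\dv(\na_\xi\xi)-\na_\xi\dv\xi-\operatorname{tr}(\na\xi)^2$ gives \eqref{E:ric}.

(b) Recall that $\square\Rm=Q(\Rm)$, where
\[
Q_{ijkl}=R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}.
\]
Since $\Rc(\xi)^\top=0$, the tensor $\sN$ has four components: the Weyl part of $\sN_{abcd}$, its traceless Ricci part, and the traceless tensors $\sN_{a\xi b\xi}$ and $\sN_{abc\xi}$. By the first Bianchi identity, the linearization of $Q$ at the cylinder acts on them by $0$, $\frac{m-2}{m-1}$, $-\frac1{m-1}$ and $0$.

The tensor $Q(\mathsf A\wedge g)$ is $O(m)$-invariant. The tensor $\square\mathsf A\wedge g$ contributes to the four components only through the traceless part of $\na_i\xi\otimes\na_i\xi$, which is $\ep_0O([Z]_1)$ by (a). The other components of $\square\sN$ are $\ep_0O([Z]_1)$, as one sees by differentiating the linear constraints on $\sN$. As $\square\ell=-1+O(\ep_0)$, we obtain
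\[
\square(\ell\,\sN)=\mathcal A\sN+\ep_0O([Z]_1),\qquad \mathcal A\le-\tfrac1{m-1}.
\]

Next, $\square\na R=2\na|\Rc|^2$ and $|\Rc|^2=\frac1m(R-K)^2+K^2+O(|\sN|^2)$. Hence
\[
(\square\na R)^\top=(1+O(\ep_0))\na^\top R+O(\na\sN).
\]
Commuting $\square$ with the projection produces only terms $\ep_0O([Z]_1)$, because $\na^\top(\na_\xi R)=O([Z]_1)$ by the symmetry of $\na^2R$. Therefore
\[
\square(\ell^{3/2}\na^\top R)=-\tfrac12\na^\top R+O(\na\sN)+\ep_0O([Z]_1).
\]
Choosing first $c_0$ and then $\ep_0$ small gives \eqref{E:Z}.

(c) We have $\square\na\Rm=\Rm*\na\Rm$. The other components of $\square U$ are smooth functions of $(\Rm,\na\Rm)$ that vanish when $U=0$. The formula for the variation of a simple eigenvalue gives
\begin{equation}\label{E:K}
\square K=\tfrac2mK(R-K)+2(\Rc-Kg)(\na_i\xi,\na_i\xi)+O(|\sN|^2).
\end{equation}
With $\square R=2|\Rc|^2$, this yields $\square(R-2K)=\frac2m(R-2K)^2+O(|U|^2)$, which is the claim on $\square\ell$. Finally, $\square\lambda=\na_\xi\square\ell+\la\na\ell,\square\xi\ra-2\la\na^2\ell,\na\xi\ra$.
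\end{proof}

Let $\omega=\min\{\ep_0,\ \ell|\sN|+\ell|K|+\ell^{3/2}|\na\Rm|\}$ where this is defined, and $\omega=\ep_0$ at all other points of $\XX$. For a neck $x\in\XX_t$, put
\[
\Omega(x)=\sup_{y\in\XX_t}\omega(y)\,e^{-d_t(x,y)/\sqrt{\ell(x)}}.
\]
Then $\sup_{\VV_\delta}\Omega\to0$ as $\delta\to0$.

\begin{lem}\label{lem:fwd}
Let $y$ be a neck at time $-1$ with $\ell(y)=1$, whose worldline survives until a time $t\le-1/\Lambda$. If $\Omega(y)\le\delta(\Lambda)$, then $\omega\le C(\Lambda)\,\Omega(y)\,e^{d_t(y(t),\cdot)}$ on $\XX_t$.
\end{lem}
\begin{proof}
Let $\rho=\log(\delta'/\Omega(y))$, with $\delta'=\delta'(\Lambda)$ small. On $B(y,\rho)$ we have $\omega\le\Omega(y)e^{d_{-1}(y,\cdot)}\le\delta'$, and integration gives $|\ell-1|\le C\delta'$. By (F3) and compactness, the curvature on $B(y,\rho-C)\times[-1,t]$ stays close to that of the shrinking cylinder, and $\na\Rm$ stays bounded. Thus $|\square U|\le C|U|$ there.

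The maximum principle with an exponential barrier gives $\omega\le C\Omega(y)e^{d_{-1}(y,\cdot)}$ in this region. There $d_t\ge d_{-1}-C$ by \cite[Lemma 8.3]{Pe}. All other points of $\XX_t$ are at distance at least $\rho-C$ from $y(t)$, so the bound is trivial for them.
\end{proof}

\begin{prop}\label{prop:mode}
For every $\eta>0$ there is $\delta>0$ with the following property. Let $\XX$ be asymptotically cylindrical but not a cylinder, and let $x\in\VV_\delta$, scaled so that $\ell(x)=1$. Then $\Omega(x)>0$, and there are constants $A,B$ with $C^{-1}\le|A|+|B|\le C$ such that
\[
Z/\Omega(x)\qquad\text{and}\qquad \lambda/\Omega(x)-(A+Bz)
\]
are smaller than $\eta$ in $C^{[1/\eta]}$ on the backward parabolic neighborhood of size $\eta^{-1}$. Here $C$ is independent of $\eta$. Moreover, $\Omega\ge c(\delta)>0$ on $\partial\VV_\delta$ for all small $\delta$.
\end{prop}
\begin{proof}
\textbf{Step 1: linearization.} Let $y_j$ be $o(1)$-necks as in Lemma \ref{lem:fwd}, with $\Omega(y_j)>0$. By that lemma and interior estimates, $U/\Omega(y_j)$ subconverges smoothly on the cylinder for $t>-1$. We mark the limits by hats. They grow at most like $e^{|z|}$, with a universal constant for $t\le-1/2$.

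By \eqref{E:Z}, $|\hat Z|\le C|t|^\gamma e^{|z|}$. By Lemma \ref{lem:alg}(b), the same holds for the scale-invariant derivatives of $\hat Z$. The function $\hat\lambda$ solves the heat equation, and $\na^\top\hat\lambda=O([\hat Z]_2)$. Its spherical mean solves the heat equation on $\R$, so it extends smoothly to $t=0$. Let $A+Bz$ be the first-order Taylor polynomial of this mean at $z=t=0$. By Lemma \ref{lem:alg}(a), for $|t|\le1/4$ and some $c_1(n)>0$,
\[
\hat\omega=c_1|t|^{-1/2}|A+Bz|+\tfrac m2|B|+O\bigl(|t|^\gamma(1+z^2/|t|)e^{|z|}\bigr).
\]
By Lemma \ref{lem:fwd}, distant points do not contribute to $\Omega(y_j(t))/\Omega(y_j)$ in the limit. Hence
\begin{equation}\label{E:lin}
\lim_j\frac{\Omega(y_j(t))}{\Omega(y_j)}=\sup_{\zeta\ge0}\Bigl(c_1\frac{|A|}{\sqrt{|t|}}+c_1|B|\zeta+\frac m2|B|\Bigr)e^{-\zeta}+O(|t|^\gamma).
\end{equation}
The supremum is nondecreasing in $t$.

\textbf{Step 2: backward growth.} Fix a large $L$ with $L^{\gamma/2}\ge2$. Let $x_j$ be the point on the worldline of $x$ with $\ell=L^j$. For small $\delta$, Lemma \ref{lem:back} and \eqref{E:lin} give
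\[
\Omega(x_{j+1})\ge\tfrac12\Omega(x_{j+2})>0\quad\Longrightarrow\quad\Omega(x_j)\ge\tfrac12\Omega(x_{j+1}).
\]
We have $\Omega(x_j)>0$ for all large $j$. Otherwise (F3) would make $\XX$ a quotient of the cylinder, and hence the cylinder. Since $\Omega(x_j)\to0$, the hypothesis of the implication holds for arbitrarily large $j$. Downward induction and Lemma \ref{lem:fwd} now give $\Omega(x)>0$ and
\begin{equation}\label{E:growth}
\Omega(x(s))\le C\,\ell(x(s))^{\gamma/2}\,\Omega(x)
\end{equation}
at all earlier times $s$.

\textbf{Step 3: conclusion.} Consider a sequence of points $x$ with $\delta\to0$. By \eqref{E:growth}, $U/\Omega(x)$ subconverges to an ancient solution with $\hat\omega\le C|t|^{\gamma/2}e^{|z|/\sqrt{|t|}}$. Apply Step 1 from an initial time tending to $-\infty$. This gives $\hat Z=0$ and $\partial_z^2\hat\lambda=0$, so $\hat\lambda=A+Bz$. The supremum in \eqref{E:lin} at $t=-1$ equals $1$, which bounds $|A|+|B|$ from both sides.

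Finally, suppose that $\Omega\to0$ along a sequence in $\partial\VV_\delta$. By \eqref{E:growth}, the limit is a quotient of the cylinder. It is the cylinder because $\NN\ge\Theta$. This is impossible, since the points are not $\delta/2$-necks.
\end{proof}

Fix $\delta_1$ so small that Proposition \ref{prop:mode} holds, with a small $\eta(n)$, along the backward worldline of every $\delta_1$-neck. We call an asymptotically cylindrical flow \textbf{monotone} if it is not a cylinder and $|\lambda|\ge\sqrt\ell\,|\na_\xi\lambda|$ on $\VV_{\delta_1/2}$.

\begin{prop}\label{prop:mono}
Let $\XX$ be asymptotically cylindrical and let $\delta$ be small. If $p_j\in\partial\VV_\delta$ have times tending to $-\infty$, then every limit of $\XX$, pointed at $p_j$ and rescaled by $\ell(p_j)^{-1}$, is monotone.
\end{prop}
\begin{proof}
The limit $\XX'$ is asymptotically cylindrical by Lemma \ref{lem:back}. It is not a cylinder by (F3).

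Call $x\in\VV_{\delta_1}$ a waist if $|\lambda|<\sqrt\ell|\na_\xi\lambda|$ at $x$. By Proposition \ref{prop:mode}, the ratio $|\lambda|/(\sqrt\ell|\na_\xi\lambda|)$ is halved, up to a small error, when we move back along the worldline until $\ell$ is multiplied by $4$. So it stays below $2$ on the backward worldline of a waist.

Let $x,y$ be waists in $\XX$, and let $D=10+\pi\sqrt{2m}$. By Lemma \ref{lem:back}, $d_s(x(s),y(s))<D\sqrt{\ell(x(s))}$ for very negative $s$. Equality never occurs, because $A+Bz$ cannot be bounded by $3|B|$ at two values of $z$ that differ by $10$ or more. Fixing $x$, we conclude that waists at times tending to $-\infty$ are $o(1)$-necks.

If $\XX'$ had a waist in $\VV_{\delta_1/2}$, this point would be a limit of such waists. Then $\XX'$ would be a cylinder by (F3).
\end{proof}

\section{Asymptotics of monotone flows}

We first fix notation for the Bryant soliton $g_B=ds^2+\psi^2g_{S^m}$, which has positive curvature operator \cite[Chapter 1]{Ch}. Normalize it by
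\[
\Rc=\na^2F,\qquad R+|\na F|^2=1,\qquad \min F=0.
\]
Write $|\na F|^2=W_0(F)$ and $\na^2F=\alpha(F)g+\beta(F)dF^2$, and let $p=\alpha+\beta W_0>0$ be the radial eigenvalue. These functions are smooth on $[0,\infty)$, and
\begin{equation}\label{E:bry}
W_0'=2p,\qquad m\alpha+p=1-W_0,\qquad W_0p'=-p+p^2+m\alpha^2 .
\end{equation}
As $F\to\infty$, we have $1-W_0\sim\frac m{2F}$, $p\sim\frac m{4F^2}$ and $\psi^2\sim2(m-1)F$. Hence $p'/p\to0$.

In this section and the next, $\XX$ is monotone. We orient $\xi$ so that $\lambda>0$. We write $O_*$ for a quantity which, with all its derivatives, is $O(e^{-\theta\ell})$ for some $\theta>4/5$, uniformly in time.

\begin{lem}\label{lem:tube}
After rescaling and a time translation, $\RR$ contains a region of necks
\[
\TT\cong S^m\times[\ell_0,\infty)\times(-\infty,0],
\]
whose last two coordinates are $\ell$ and $t$. On $\TT$,
\[
\na\ell=\xi+O(\ell^{-1/2}),\qquad \square\ell=-1+O(\ell^{-1}),\qquad |\square\xi|\le C\ell^{-2},\qquad Z=O_* .
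\]
\end{lem}
\begin{proof}
In Proposition \ref{prop:mode}, $B\to0$ as $\delta\to0$, since otherwise $\lambda$ would have a nondegenerate zero at bounded distance. So for small $\delta$ we have on $\overline{\VV_\delta}$
\[
\Omega^2\asymp\vartheta,\qquad \ell\,\square\vartheta\ge\tfrac12\vartheta,\qquad \ell\,\partial_t\sqrt\vartheta\ge\tfrac14\sqrt\vartheta,
\]
and $b=\ell|\na\log\lambda|^2$ is small. Also $\vartheta\ge c$ on $\partial\VV_\delta$.

By Lemma \ref{lem:alg}(c), $\square\log\lambda=|\na\log\lambda|^2+O(\sqrt\vartheta/\ell)$, with corresponding bounds on the derivatives of the error. The Bochner formula then gives $\ell\,\square b\le-\frac12b+C\vartheta$. Lemma \ref{lem:mp}, applied to $b-C'\vartheta$, yields $b\le C'\vartheta$. By interior estimates,
\[
|\partial_t\log\lambda|\le C\sqrt\vartheta/\ell\le C\,\partial_t\sqrt\vartheta .
\]
Thus $\lambda$ has a positive limit along each backward worldline. By Lemma \ref{lem:back}, the limit is the same for all of them. We rescale it to $1$, so that $\log\lambda=O(\sqrt\vartheta)$ and $\vartheta\asymp\ell^{-1}$.

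In particular, $\ell$ is bounded on $\partial\VV_\delta$. For large $\ell_0$, the components of the slices of $\VV_\delta\cap\{\ell\ge\ell_0\}$ are therefore half-infinite tubes. Choose one, translate its time to $0$, and follow it backward. This defines $\TT$.

By \eqref{E:Z} and Kato's inequality, $\ell\,\square|Z|^{21/20}\le-\gamma|Z|^{21/20}$. After increasing $\ell_0$, we have $\square e^{-\theta\ell}\ge\frac1{20}e^{-\theta\ell}$ for $\frac45\le\theta\le\frac9{10}$. Lemma \ref{lem:mp} gives $|Z|^{21/20}\le Ce^{-9\ell/10}$, and interior estimates at unit scale give $Z=O_*$. The other claims follow from Lemma \ref{lem:alg} and $\la\square\xi,\xi\ra=|\na\xi|^2$.
\end{proof}

We will increase $\ell_0$ finitely many times without comment. For a solution of $\square u=0$, we put
\begin{gather*}
F=u-t,\qquad W=|\na u|^2,\qquad h=\Rc-\na^2u,\qquad D_t=\partial_t+\na_{\na u},\\
\EE=1-W-\Delta u,\qquad \DD=R-2\Delta u+1-W=\EE+\operatorname{tr}h .
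\end{gather*}
Direct computation gives
\begin{gather}
\square\DD=2|h|^2,\qquad \square\EE=-2\la h,\na^2u\ra,\qquad \square h=2\Rm(h),\label{E:id1}\\
D_tF=-\EE,\qquad D_tW=2h(\na u,\na u)-2\la\na\EE,\na u\ra,\label{E:id2}\\
\dv(e^F\na u)=(1-\EE)e^F,\qquad \dv(e^Fh)=\tfrac12e^F\na\DD .\label{E:id3}
\end{gather}
Where $W<1$, we also put $\sigma=W_0^{-1}(W)$ and $P=\sigma-F$. On the Bryant soliton, $h$, $\EE$, $\DD$ and $P$ all vanish.

We identify compact subsets of $\TT$ with their images in the approximants $M_i$.

\begin{prop}\label{prop:u}
There are $s_i\to-\infty$ and solutions $u_i$ of the heat equation on $M_i\times[s_i,0]$, with $|\na u_i|\le1$, which converge smoothly on $\TT$ to a function $u$. On $\TT$ we have $F\sim\ell$, and
\[
h,\quad \EE,\quad \DD,\quad P,\quad \na u-\sqrt W\xi,\quad \na^2u-\alpha(F)g-\beta(F)du^2
\]
are all $O_*$. In particular, $\Rm>0$ on $\TT$.
\end{prop}
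\begin{proof}
For very negative $s$, choose a smooth function $\chi_s$ with compact support in $(\frac12\sqrt{|s|},\infty)$, such that $|\chi_s'|\le1$ and $\chi_s'=1$ on $[\sqrt{|s|},s^2]$. For $i$ large, solve the heat equation on $M_i$ from time $s$, with initial data $\chi_s(\ell)$ on the tube and $0$ elsewhere. The Lipschitz constant of the solution is at most $1+o(1)$ as $s\to-\infty$. Since $\square|\na u_i-\xi|\le C\ell^{-2}$, the maximum principle on $\{\ell_0\le\ell\le s^2\}$ gives
\[
|\na u_i-\xi|\le\frac C\ell+C|s|^{-1/4}+3e^{\frac14(\sqrt{|s|}-\ell)-\frac18(t-s)}+\frac{3(\ell+2(t-s))}{s^2}.
\]
Let $s=s_i\to-\infty$ slowly, divide by the Lipschitz constants, and subtract constants. A subsequence converges to a function $u$ with $|\na u-\xi|\le C/\ell$.

Interior estimates give $\na^2u=\na\xi+O(\ell^{-3/2})$. Both $\na\xi$ and $\Rc$ equal $\Pi/(2\ell)+O(\ell^{-3/2})$, so $|h|\le C\ell^{-3/2}$. By \eqref{E:id1}, $\square|h|\le(1+o(1))|h|/\ell$ as $\ell\to\infty$. For every $\ep>0$, the function $Ce^{-9\ell/10}+\ep\ell^{-5/4}$ is a strict supersolution. It dominates $|h|$ at $\ell=\ell_0$ and for large $\ell$. Apply Lemma \ref{lem:mp} to the quotient minus $1$, and let $\ep\to0$. This gives $h=O_*$. The same argument, with barrier $Ce^{-\theta\ell}+\ep$, gives $\EE=O_*$. Hence $\DD=O_*$ and $R+W=1+O_*$.

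Differentiating the last relation gives $\na R=-2\Rc(\na u)+O_*$. Since $\na^\top R=O_*$, we get $\na u=\sqrt W\xi+O_*$, and then $mH\sqrt W=R-K+O_*$. The contracted Bianchi identity becomes
\[
\sqrt W\,\na_\xi K=-K+K^2+\tfrac1m(1-W-K)^2+O_* .
\]
Also $\na\sigma=(K/p(\sigma))\na u+O_*$ and $\sigma\sim\ell$. Comparison with \eqref{E:bry} gives
\[
\na_\xi\bigl(K-p(\sigma)\bigr)=(-1+o(1))\bigl(K-p(\sigma)\bigr)+O_* .
\]
Integrating outward, we find $K-p(\sigma)=O_*$. Thus $\na P=O_*$, and $\partial_tP=O_*$ by \eqref{E:id2}. So $P$ tends to a time-independent constant as $\ell\to\infty$, and we absorb this constant into $u$. The formula for $\na^2u$ follows. Finally, $K\ge c\ell^{-2}$ and $\sN=O_*$ imply $\Rm>0$.
\end{proof}

\section{Rigidity of the cap}

We now work on the smooth approximants, and we usually omit the index $i$.

For $a\in\R$, the function $R-2a\Delta u+a^2(1-W)$ is a supersolution of the heat equation, with source $2|\Rc-a\na^2u|^2$. Its value at $x$ is at least its integral against $\nu_{x;s}$. We average this over $s\in[s_i/2,s_i/4]$, using $R\ge-o(1)$, $W\le1$ and $\iint|\na^2u|^2d\nu_x\,ds\le\frac12$. On bounded time intervals, this gives
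\begin{equation}\label{E:pos}
R-2a\Delta u+a^2(1-W)\ge-o(1)(1+|a|)\qquad\text{as }i\to\infty.
\end{equation}
Taking $a=1\pm\eta$, we obtain
\begin{equation}\label{E:DE}
2\eta|\EE|\le\DD+\eta^2+o(1)\qquad\text{for }0\le\eta\le1.
\end{equation}

Fix a large $r_0$. For $r\ge r_0$, let $\Sigma_{t,r}$ be the cross-section $\{F=r\}$ of the tube at time $t$.

\begin{lem}\label{lem:cap}
There is a constant $C$ such that the following holds for every $T$, all $i\ge i(T)$ and all $t\in[-T,0]$. On the side of decreasing $F$, the sphere $\Sigma_{t,r_0}$ bounds a compact domain $\CC_t\subset M_i$, and
\[
|\CC_t|\le C,\qquad |F|\le C\ \text{ and }\ W\le1-C^{-1}\ \text{ on }\CC_t .
\]
\end{lem}
\begin{proof}
In this proof, the tube is the region $\{r_0<F<\Lambda_i\}$ of $\TT$, where $\Lambda_i\to\infty$ slowly. Let $y\in M_i\times\{t\}$ and $\nu_y^\tau=\nu_{y;t-\tau}$. Since $e^{au+a^2t}$ is a supersolution for each $a$,
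\begin{equation}\label{E:conc}
\nu_y^\tau\bigl(|F-F(y)-\tau|\ge\rho\bigr)\le2e^{-\rho^2/4\tau}.
\end{equation}
Let $\chi$ be a cutoff function of the tube, equal to $1$ away from two collars of unit width, and let $\pi_y(\tau)=\int\chi\,d\nu^\tau_y$. For bounded $F(y)$ and $\tau$, \eqref{E:conc} gives
\[
|\pi_y'(\tau)|\le C\exp\Bigl(-\frac{(F(y)+\tau-r_0-1)_+^2}{4\tau}\Bigr)+o(1).
\]
So there are constants $C_1,C_2$ such that, on bounded intervals and for large $i$, $\pi_y$ varies by at most $0.01$ on $\tau\ge2F(y)_-+C_2$. If $F(y)\ge C_1$, this holds on all of $\tau\ge0$. Fix a point $x$ of the tube at time $t$ with $F(x)=C_1$. Then $\pi_x\ge0.99$.

Let $D$ be arbitrary and $i\ge i(D,T)$. Suppose that $y$ lies outside the tube and $d_{W_1}(\nu_x^D,\nu_y^D)\le D$. Then $|F(y)|\le C_1+D$. For large $\tau$, most of $\nu_x^\tau$ lies at depth about $\tau$ in the tube. By the monotonicity of $d_{W_1}$, we get $\pi_y(\tau)\ge0.95$ for large $\tau$. Since $\pi_y(0)=0$, it follows that $F(y)<C_1$.

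It also follows that $\pi_y(\tau)\ge0.9$ at $\tau=2F(y)_-+C_2$. If $F(y)_-$ were large, then \eqref{E:conc} and $R\sim m/(2F)$ would give $\int R\,d\nu_y^\tau\ge0.8\,m/\tau$. This contradicts the bound $\int R\,d\nu_y^\tau\le n/(2\tau)$ of \cite{Ba1}. Hence $|F(y)|\le C$.

Consequently, at a fixed $\tau_0$, both $\nu_x^{\tau_0}$ and $\nu_y^{\tau_0}$ give mass at least $1/2$ to a segment of the tube on which $F\le C$. The variance bound gives $d_{W_1}(\nu_x^{\tau_0},\nu_y^{\tau_0})\le C_3$. Moreover, $1-W(y)\ge\int(1-W)\,d\nu_y^{\tau_0}\ge C^{-1}$. None of these constants depends on $D$ or $T$.

Let $\CC_t$ be the component of the complement of the tube that contains $\Sigma_{t,r_0}$. Take $D$ large. By continuity in $y$, the estimates above hold on all of $\CC_t$. In particular, $\CC_t$ does not meet the far end of the tube. It lies in a $P^*$-neighborhood of bounded size, so its volume is bounded by \cite[Theorem 9.8]{Ba1}. Since $M_i$ has bounded geometry, $\CC_t$ is compact.
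\end{proof}

Let $\CC_t(r)$ be the domain bounded by $\Sigma_{t,r}$. For functions $\phi$ supported in some $\CC_t(r)$, define
\[
\Av[\phi]=\lim_{T\to\infty}\lim_{i\to\infty}\frac1T\int_{-T}^0\int\phi\,e^F\,dV\,dt,
\]
where the limits are taken along fixed ultrafilters. We have $\frac d{dt}\int\phi e^F=\int(D_t\phi-\DD\phi)e^F$. Thus, for uniformly bounded $\phi$,
\begin{equation}\label{E:av}
\Av[D_t\phi-\DD\phi]=0 .
\end{equation}

\begin{prop}\label{prop:steady}
For every $r$, $\Av\bigl[1_{\CC(r)}(|\DD|+|\EE|)\bigr]=0$.
\end{prop}
\begin{proof}
Fix a large $r_1$, exceeding the values of $F$ on $\CC_t$. For a function $\phi$ on $\TT$ and $s\ge r_1$, let $\bar\phi(s)$ be the time average of $\int_{\Sigma_{t,s}}\phi\,e^F|\na u|^{-1}$. Testing \eqref{E:av} and the divergence theorem against functions of $F$, we find
\begin{equation}\label{E:rules}
\overline{D_t\phi}=\overline{\DD\phi}-\bigl(\overline{\EE\phi}\bigr)',\qquad \overline{e^{-F}\dv(e^FX)}=\bigl(\overline{\la X,\na u\ra}\bigr)'.
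\end{equation}
Put $\mathsf d=\overline\DD\ge0$, $\mathsf e=\overline\EE$ and $\mathsf v=\overline{h(\na u,\na u)}$. These are $O(e^{s/4})$. The average of a product of two $O_*$ terms is $O(e^{-s/2})$, as are its derivatives. We write $\equiv$ for equality modulo such terms. By \eqref{E:id3} and \eqref{E:rules},
\[
\overline{\la\na\phi,\na u\ra}\equiv(W_0\bar\phi)'-\bar\phi\qquad\text{if }\phi=O_* .
\]

Take $\phi=1$ and then $\phi=W-W_0(F)$ in \eqref{E:rules}. Using \eqref{E:id2}, we get
\[
\mathsf e'=\mathsf d,\qquad \mathsf v\equiv W_0\mathsf d-(1-p)\mathsf e .
\]
The second identity in \eqref{E:id3} gives
\[
\tfrac12\la\na\DD,\na u\ra=e^{-F}\dv(e^Fh(\na u))-\la h,\na^2u\ra.
\]
Averaging it and using Proposition \ref{prop:u}, we obtain
\begin{align*}
\tfrac12\bigl((W_0\mathsf d)'-\mathsf d\bigr)&\equiv\mathsf v'-\alpha(\mathsf d-\mathsf e)-\beta\mathsf v\\
&\equiv(W_0\mathsf d)'-\mathsf d+\bigl(p'+\alpha+\beta(1-p)\bigr)\mathsf e .
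\end{align*}
The coefficient of $\mathsf e$ vanishes by \eqref{E:bry}. Hence $(W_0\mathsf d)'-\mathsf d=O(e^{-s/2})$. Nonzero solutions of the homogeneous equation grow at least like $e^s$, so $\mathsf d=O(e^{-s/2})$.

Now let $\zeta\ge0$ have compact support in $[r_1,\infty)$. Pairing $\square\DD\ge0$ with $\zeta(F)e^F$ gives
\[
\Av\bigl[\DD\,\bigl(W\zeta''+(1-2\EE)\zeta'-\DD\zeta\bigr)\bigr]\le0 .
\]
Since $\mathsf d$ decays exponentially, this remains true for $\zeta=(s-r_1)_+^3$. For this choice the inner bracket is at least $\zeta'/2$. Therefore $\mathsf d=0$, and $\mathsf e=0$ by \eqref{E:DE}.

Finally, let $\zeta$ be a cutoff equal to $1$ on $(-\infty,r]$, with $r>r_1$. By \eqref{E:av} and \eqref{E:id2},
\[
\Av[\zeta(F)\DD]=-\Av[\zeta'(F)\EE]=-\int\zeta'\mathsf e\,ds=0 .
\]
The left side includes the whole cap, so the proposition follows from \eqref{E:DE}.
\end{proof}

\begin{prop}\label{prop:P}
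For every $r$, $\Av[1_{\CC(r)}P_+]=0$.
\end{prop}
\begin{proof}
Evaluate $\alpha,\beta,p$ at $\sigma$, and put $\mathsf H=\alpha g+\beta\,du^2$. Then
\[
\square W=-2|\na^2u|^2=-2|\na^2u-\mathsf H|^2-4\alpha\Delta u-2\beta\la\na W,\na u\ra+2(m\alpha^2+p^2).
\]
Substitute $W=W_0(F+P)$, $\square F=-1$ and $\Delta u=1-W-\EE$. By \eqref{E:bry}, this becomes
\begin{equation}\label{E:P}
p\,\square P=-|\na^2u-\mathsf H|^2+2\alpha\EE+2(p'-\beta p)\la\na P,\na u\ra+p'|\na P|^2 .
\end{equation}

Given $c>0$, take $r$ so large that $|P|<c$ on $\Sigma_{t,r}$. By Lemma \ref{lem:cap}, $F$ and $\sigma$ are bounded on $\CC_t(r)$. Let $w>0$ solve $w'/w=1+2p'/p-2\beta$, and extend it smoothly to $\R$. Then \eqref{E:P} implies
\[
w(\sigma)D_tP\le\dv\bigl(w(\sigma)\na P\bigr)+C|\na P|^2+C|\EE| .
\]
Multiply by $(P-c)_+e^{\Lambda P}$, with $\Lambda$ large, and integrate over $\CC_t(r)$. The left side of the product is $D_t\Psi+\Psi_F\EE$, where
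\[
\Psi(F,P)=\int_c^Pw(F+q)(q-c)_+e^{\Lambda q}\,dq .
\]
Since $\int D_t\Psi=\frac d{dt}\int\Psi+\int\Psi(\DD-\EE)$, we get
\[
\frac d{dt}\int\Psi+C^{-1}\int|\na(P-c)_+|^2\le C\int(|\DD|+|\EE|).
\]
By Proposition \ref{prop:steady}, $\Av[1_{\CC(r)}|\na(P-c)_+|^2]=0$. The first identity in \eqref{E:id3} gives
\[
\int(P-c)_+e^F\le C\int\bigl(|\na(P-c)_+|+|\EE|\bigr).
\]
As $c$ is arbitrary, the proof is complete.
\end{proof}

By Propositions \ref{prop:steady} and \ref{prop:P}, we can choose $t_j\to-\infty$ and $i_j\to\infty$ such that, on $M_{i_j}$,
\begin{equation}\label{E:good}
\int_{\CC_{t_j}(j)}\bigl(|\DD|+|\EE|+P_+\bigr)\,dV\to0 .
\end{equation}
Translate $t_j$ to $0$. Taking $i_j$ large and passing to a subsequence, we may assume that the tubes $\{F>r_0\}$ in $\XX$ and in $M_{i_j}$ converge smoothly to the same limit $\TT^\infty$. It satisfies the estimates of Proposition \ref{prop:u}, and $P\le0$ at time $0$. The nonnegative supersolution $\DD$ vanishes at time $0$. By the strong maximum principle, $\DD=0$, $h=0$ and $\EE=0$ on $\TT^\infty_{\le0}$.

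\begin{prop}\label{prop:mass}
Every slice $\TT^\infty_t$ with $t\le0$ is isometric to an end of the Bryant soliton.
\end{prop}
\begin{proof}
\textbf{Step 1: the conformal factor.} On the Bryant soliton, let $\rho=\exp\int ds/\psi$, normalized by $\rho/\psi\to1$ at the tip, and let $\Phi(F)=(\rho/\psi)^{(n-2)/2}$. Then $\Phi^{4/(n-2)}g_B$ is the Euclidean metric, and $\Phi\le e^{C\sqrt F}$. With $c_n=\frac{4(n-1)}{n-2}$, we have $c_n\Delta\Phi=R\Phi$. So $\Phi'>0$, and
\[
c_nW_0\Phi''=(1-W_0)G,\qquad G:=\Phi-c_n\Phi' .
\]
Hence $G(0)=0$ and $G'+\frac{1-W_0}{W_0}G=\Phi'$. It follows that $G>0$ for $F>0$.

Extend $\Phi$ to a smooth positive function on $\R$. On an approximant, the scalar curvature of $\Phi(F)^{4/(n-2)}g$ is $\Phi^{-(n+2)/(n-2)}S$, where
\[
S=R\Phi-c_n\Delta\Phi=S_0+O(|\DD|+|\EE|),\qquad S_0=G(1-W)-c_n\Phi''W .
\]
For $F>0$ we have $S_0=G\,(W_0(F)-W)/W_0(F)$. Thus $S_0>0$ where $P<0$, and $S_0\ge-CP_+$ on $\CC_t(r)$.

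\textbf{Step 2: closing up the end.} On $\TT^\infty_0$, use the flow of $\na u/W$ to write $g=dF^2/W+g_F$. By Proposition \ref{prop:u}, $\partial_Fg_F=(2\alpha/W_0)g_F+O_*$, and $\alpha/W_0=\psi'/\psi$. So $\psi^{-2}g_F$ converges exponentially. The limit is the unit round metric, because the necks converge to the cylinder. Therefore $g-g_B=O(e^{-F/2})$ in $C^2$.

Suppose that $P<0$ somewhere on $\TT^\infty_0$. Then $S\ge c>0$ on a ball $B$, and $S\ge0$ on $\TT^\infty_0$. Interpolate between $g$ and $g_B$ on $\{r\le F\le r+1\}$, and apply the conformal factor. The new metric is Euclidean for $F\ge r+1$. As in \cite{Lo}, we close it up by identifying opposite faces of a large cube. The same construction on $\CC_{t_j}(r+1)$ gives a closed manifold $Y_j=T^n\#X_j$. On $Y_j\setminus\CC_{t_j}$, the metrics converge smoothly as $j\to\infty$.

Let $\mathcal Q$ be the quadratic form of the conformal Laplacian on $Y_j$. Away from the flat region, its integrand is $(c_n\Phi^2|\na\phi|^2+\Phi S\phi^2)\,dV$. In the limit, $|\Phi S|\le Ce^{-r/2+C\sqrt r}$ on the interpolation region. On $\{r_0\le F\le r+1\}$ we have the Poincar\'e inequality
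\[
\int\phi^2\le Cr^C\Bigl(\int|\na\phi|^2+\int_B\phi^2\Bigr).
\]
So we can fix a large $r$ such that, for all large $j$, the part of $\mathcal Q$ on $Y_j\setminus\CC_{t_j}$ is at least $c\int_{Y_j\setminus\CC_{t_j}}(|\na\phi|^2+\phi^2)$.

\textbf{Step 3: the cap.} By \eqref{E:good}, there are sets $E_j\subset\CC_{t_j}$ with $|E_j|\to0$ such that $S\ge-o(1)$, $|\EE|\le\frac12$ and $R\le2$ on $\CC_{t_j}\setminus E_j$. On $E_j$, \eqref{E:pos} gives $S\ge cR-C$ and $|\EE|\le R+C$. Put
\[
\|\phi\|^2=\int_{Y_j}|\na\phi|^2+\int_{Y_j\setminus\CC_{t_j}}\phi^2+\int_{E_j}(R+1)\phi^2 .
\]
Then
\[
\mathcal Q(\phi)\ge c\|\phi\|^2-C\int_{E_j}\phi^2-o(1)\int_{\CC_{t_j}}\phi^2 .
\]
Multiply the first identity in \eqref{E:id3} by $\phi^2$ and by a cutoff equal to $1$ on the cap. Integration gives $\int_{\CC_{t_j}}\phi^2\le C\|\phi\|^2$, and hence also $\int_{\CC_{t_j}}R\phi^2\le C\|\phi\|^2$.

If $\|\phi\|=1$, the logarithmic Sobolev inequality $\boldsymbol\mu(g,1)\ge-Y$ now bounds $\int_{\CC_{t_j}}\phi^2\log_+\phi^2$. Hence $\int_{E_j}\phi^2=o(1)$, uniformly in $\phi$. So $\mathcal Q$ is positive definite for large $j$, and $Y_j$ carries a metric of positive scalar curvature. This contradicts Theorem \ref{thm:pmt}.

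Thus $P=0$ at time $0$, and at earlier times by \eqref{E:id2}. Now \eqref{E:P} gives $\na^2u=\mathsf H$. The computation at the start of Step 2 then holds without error terms, and gives $g=g_B$.
\end{proof}

\begin{thm}\label{thm:bry}
Every monotone flow is the Bryant soliton.
\end{thm}
\begin{proof}
The translates of $\XX$, pointed in $\Sigma_{t_j+1,r_0}$, subconverge to a limit flow $\XX^\infty$ containing $\TT^\infty_{\le0}$. For $t\le0$, the slice $\RR^\infty_t$ is connected and real analytic \cite{Ko}, and it contains an open subset of the Bryant soliton. By analytic continuation of local isometries, it is locally isometric to the Bryant soliton everywhere. By Lemma \ref{lem:rem}, it is complete. It is therefore the Bryant soliton, since every isometry of the latter fixes the tip.

Consequently, for large $j$, $\XX_{t_j}$ is the union of the tube and a smooth compact cap with $\Rm>0$. By (F3), $\XX$ continues from $t_j$ as a complete flow with bounded, positive curvature operator. Up to time $0$, the cap has bounded diameter and is attached to a tube segment of definite volume. So the curvature cannot blow up, by \cite[Corollary 11.6]{Pe}. Thus $\XX_{\le0}$ is a smooth noncollapsed ancient flow with $\Rm>0$. Its curvature is bounded by Hamilton's Harnack inequality.

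By Lemma \ref{lem:cap}, the caps have uniformly bounded volume, and hence uniformly bounded diameter. Any limit of time translates has $\Rm>0$ on the tube, and so everywhere, by the strong maximum principle. Thus $\Rm$ is uniformly positive on the caps, and the flow has uniformly positive isotropic curvature. We conclude by Theorem \ref{thm:kappa} and (F3).
\end{proof}

\section{Proof of the main theorem}

The following theorem contains Theorem \ref{thm:A}.

\begin{thm}\label{thm:main}
An asymptotically cylindrical limit flow is the shrinking cylinder, the Bryant soliton or Perelman's solution.
\end{thm}
\begin{proof}
Suppose that $\XX$ is not a cylinder, and fix a small $\delta$. By Proposition \ref{prop:mono}, Theorem \ref{thm:bry} and (F3), we have:
\begin{itemize}
\item[$(*)$] At points of $\partial\VV_\delta$ with time at most $t_0$, the rescaled flow is arbitrarily close to the Bryant soliton, provided that $t_0$ is negative enough. The base point lies within distance $C(\delta)$ of the tip.
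\end{itemize}

\textbf{Step 1: positivity on the necks.} Put $q=K/R$ and $\Gamma=\vartheta+Nq^2$, where $N=7/\gamma$. By Proposition \ref{prop:mode} and \eqref{E:ric}, near $x\in\overline{\VV_\delta}$ we have, up to errors that are small in $C^2$,
\[
q/\Omega(x)\approx-B,\qquad \Gamma/\Omega(x)^2\approx(A+Bz)^2/|t|+NB^2 .
\]
Hence, for small $\delta$,
\[
\Gamma\asymp\Omega^2,\qquad \ell|\square\Gamma|+\sqrt\ell|\na\Gamma|\le C\Gamma,\qquad \ell\,\square\Gamma^2\ge-\gamma\Gamma^2 .
\]
By \eqref{E:K} and $\square R=2|\Rc|^2$,
\[
\square q-2\la\na\log R,\na q\ra=\tfrac2m(1+o(1))\bigl(Rq^2+|\na\xi|^2\bigr)+O(|Z|^2/\ell)\ge c\,\Gamma/\ell,
\]
where $o(1)$ refers to $\delta\to0$.

Since $K>0$ on the Bryant soliton, $(*)$ gives a small $c_2>0$ with $q\ge c_2\Gamma$ on $\partial\VV_\delta$ for $t\le t_0$. For any $\ep>0$, it also gives $|Z|\le\ep\Gamma$ there, after decreasing $t_0$. Apply Lemma \ref{lem:mp} to $c_2\Gamma-q$, with $a(\phi)=c\phi^2$, and to $|Z|^2-\ep^2\Gamma^2$, with $a(\phi)=\gamma\phi$. We obtain
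\begin{equation}\label{E:final}
q\ge c_2\Gamma,\qquad |Z|\le\ep\Gamma\qquad\text{on }\VV_\delta\cap\{t\le t_0\}.
\end{equation}
For $\ep\ll c_2$, this implies $\Rm>0$ on this set.

\textbf{Step 2: completeness.} Let $t\le t_0$. By $(*)$ and connectedness, $\RR_t$ consists of a tube of $\delta$-necks and at most two caps, each close to a compact piece of the Bryant soliton. Thus $\Rm>0$ on $\RR_t$.

Suppose that the tube has an end without a cap, and orient $\xi$ toward it. Put $\varsigma=\sqrt\ell\,H$. By \eqref{E:ric}, \eqref{E:final} and interior estimates for $Z$,
\[
\sqrt\ell\,\na_\xi\varsigma\le-\tfrac1m\ell K+C\ep\Gamma\le-c\,\Gamma<-c'\varsigma^2 .
\]
The integral curves of $\sqrt\ell\,\xi$ in the end exist for all positive parameters, and $\varsigma$ is bounded along them. The inequality therefore forces $\varsigma>0$. So $\ell$ increases along the end, which is complete and has bounded curvature. Hence $\XX_t=\RR_t$ is smooth with bounded curvature.

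\textbf{Step 3: conclusion.} The curvature bound is locally uniform in time. Forward in time this is (F3). Backward in time it follows from Lemma \ref{lem:back} and the compactness of the caps. Thus $\XX_{\le t_0}$ is a complete noncollapsed ancient flow with $\Rm>0$, and its curvature is bounded by the Harnack inequality.

Every point is close to the cylinder or to a fixed compact piece of the Bryant soliton, so the isotropic curvature is uniformly positive. If the manifold is compact, it is a union of two balls, and it is diffeomorphic to $S^n$ by \cite{BW}. The round sphere is not asymptotically cylindrical. Theorem \ref{thm:kappa} and (F3) finish the proof.
\end{proof}

\section{Canonical neighborhoods of neck singularities}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose that the conclusion fails at points $x_i^*=(x_i,t_i)$ with $\delta_i\to0$. Among the scales that define the cylindrical tangent flow, choose $\tau_i\to0$ with $\delta_i^2/\tau_i\to0$. By the monotonicity of $d_{W_1}$, the flows pointed at $x_i^*$ and rescaled by $\tau_i^{-1}$ converge to the cylindrical soliton.

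At very small scales, the flow at $x_i^*$ is almost Euclidean. After decreasing $\eta_0$, there is therefore a largest $\tau_i'<\tau_i$ with $\mathbf d(x_i^*,\tau_i')=\eta_0$, and $\tau_i'/\tau_i\to0$. Let $\XX$ be a limit at the scales $\tau_i'$. Its tangent flows at infinity are within $\eta_0$ of the cylinder, so $\XX$ is asymptotically cylindrical by Theorem \ref{thm:rig}. We apply Theorem \ref{thm:main}.

If $\XX$ is Perelman's solution, then $M$ has positive curvature operator at some time. By \cite{BW} it has no cylindrical tangent flow, a contradiction.

If $\XX$ is a cylinder that becomes extinct at time $0$, then its conjugate heat flow has variance tending to $0$. It is thus the measure of the cylindrical soliton, which contradicts $\mathbf d(x_i^*,\tau_i')=\eta_0$.

So $\XX$ is the Bryant soliton or a cylinder that is smooth at time $0$. By (F3), the flows pointed at $x_i^*$ converge to it smoothly through time $0$. This contradicts the choice of $x_i^*$.
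\end{proof}

\end{document}
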